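\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\demph}[1]{{\sl #1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

\title[Flat Bands and Spectral Edges]{Flat Bands and the Spectral Edges Conjecture for Periodic Graph Operators}
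\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dispersion relation, periodic graph operators, flat bands, spectral edges.}

\begin{document}

\begin{abstract}
For a connected $\ZZ^d$-periodic graph with any fixed potential and generic edge weights, we determine all flat bands and show that, when $d\le2$, every other spectral edge is nondegenerate. This proves the spectral edges conjecture for all connected $\ZZ$- and $\ZZ^2$-periodic graphs. For $d\ge 3$ we characterize combinatorially the graphs that satisfy the conjecture.
\end{abstract}

\maketitle

\section{Introduction and main results}

The spectrum of a periodic graph operator is the union of the ranges of finitely many band functions on a torus. Effective masses, Liouville theorems and Green function asymptotics all depend on these functions having nondegenerate extrema at the edges of the spectrum \cite{Ku}. A flat band, which is an eigenvalue of infinite multiplicity, is the most degenerate behavior possible.

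Flat bands do occur on connected graphs \cite{SY}, but they are rare. Faust and Liu \cite{FL} proved that they are absent when the edge weights and the potential are both generic. Faust and Kachkovskiy \cite{FK} reached the same conclusion for fixed nonzero weights and generic potentials. Generic irreducibility of the Bloch variety was then studied by Faust and Liu \cite{FL2} and by Li \cite{Li}. These results keep a band function from being constant, but do not describe its critical points. The expected description is the following.

\begin{quote}
\textbf{Spectral edges conjecture} (\cite[Conjecture 5.25]{Ku}; see \cite{DKS,FS2} for graphs).
\textit{For generic parameters, each spectral edge is attained by a single band function, at isolated points, with nondegenerate Hessian.}
\end{quote}

For Schr\"odinger operators on $\RR^d$, the first assertion is due to Klopp and Ralston \cite{KR}, and the other two were recently proved by Tao and Yang \cite{TY}. On graphs it is not enough to vary the potential: Filonov and Kachkovskiy \cite{FiK} found a $\ZZ^2$-periodic counterexample with unit weights. With generic weights, the conjecture was verified for a two-atom $\ZZ^2$-periodic graph by Do, Kuchment and Sottile \cite{DKS}, and for further graphs, including two infinite families, by Faust and Sottile \cite{FS1,FS2}. The discrete problem is described as open in \cite{RST}.

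Call $\lambda$ a \demph{deficient value} of a potential if the potential equals $\lambda$ on an independent set of vertices of the quotient graph that has fewer neighbors than elements. Such a value is a flat band for all weights, by the familiar sublattice imbalance argument \cite{Su,Lieb}.

\begin{Theorem}\label{Thm:A}
Let $\Gamma$ be a connected $\ZZ^d$-periodic graph, and fix an arbitrary real periodic potential. For all real edge weights outside a proper algebraic set, the following hold.
\begin{enumerate}
\item The flat bands are exactly the deficient values of the potential.
\item If $d\le2$, every other spectral edge is attained by a single band function, at finitely many points, with definite Hessian.
\item If $d\ge3$, every other spectral edge is attained on a set of dimension at most $d-2$.
\end{enumerate}
\end{Theorem}

A potential with distinct values on the fundamental domain has no deficient value. Part (1), which also holds over $\CC$, therefore contains the theorem of \cite{FL} on connected graphs, and part (2) proves the conjecture for $d\le 2$. The bound in (3) is sharp. Whether a graph with $d\geq3$ satisfies the conjecture is decided by the presence of a set of vertices that we call an \demph{obstruction} (Definition~\ref{Def:adm}). This is a finite list of rank conditions on the quotient graph.

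\begin{Theorem}\label{Thm:B}
Let $\Gamma$ be a connected $\ZZ^d$-periodic graph.
\begin{enumerate}
\item If $\Gamma$ has no obstruction, then for every real potential with distinct values and generic edge weights, all spectral edges are nondegenerate. The same holds for generic pairs of potentials and weights.
\item If $\Gamma$ has an obstruction, then for a nonempty open set of real potentials and positive weights, some spectral edge is attained on a manifold of positive dimension.
\item There is no obstruction in each of the following cases: {\rm(a)} $d\le2$; {\rm(b)} $\Gamma$ is the nearest neighbor lattice $\ZZ^d$ with period lattice $q_1\ZZ\oplus\dots\oplus q_d\ZZ$; {\rm(c)} $\Gamma$ is any connected periodic graph whose period lattice $\ZZ^d$ has been replaced by $N\ZZ^d$, with $N$ sufficiently large.
\end{enumerate}
\end{Theorem}

The work closest to ours is that of Alon, Berkolaiko and Goresky \cite{ABG}, who classified the smooth critical points for maximal abelian covers. They sort critical points by the support of the eigenvector, split the other vertices into a boundary and a remainder, and compute the Hessian accordingly. We use the same decomposition. Stable nonisolated extrema in higher dimensions are also not new in themselves; see \cite{BK,ABG}. In a maximal abelian cover, a critical eigenvector with simple eigenvalue carries no current on any edge, so it is determined by a real matrix. On a general periodic graph only the total current vanishes, and supports may be disconnected. Handling these two features is the main work below. Part (3c) of Theorem~\ref{Thm:B} may be compared with \cite{PS}, and the bound $d-2$ with the results of \cite{Liu} for unit weights on $\ZZ^d$.

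We do not treat critical points off the real torus. We also do not treat fixed edge weights, so Theorem~\ref{Thm:A}(1) complements \cite{FK} and does not imply it.

The proof studies the Rayleigh quotient as a function of the vector and the quasimomentum together. It has five steps.
\begin{itemize}
\item[Step 1] For generic weights and potentials, three transversality conditions hold at every energy. See Section~\ref{Sec:Generic}.
\item[Step 2] These conditions are invariant under rescaling the vertices, which allows us to fix the potential. See Section~\ref{Sec:Scaling}.
\item[Step 3] The conditions determine the critical sets and their Hessians. See Section~\ref{Sec:Structure}.
\item[Step 4] We treat the energies that the potential takes more than once. See Sections~\ref{Sec:Flat} and~\ref{Sec:Repeated}.
\item[Step 5] We build a degenerate edge from each obstruction. See Section~\ref{Sec:Final}.
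\end{itemize}

\section{Background and Main Results}

\subsection{Periodic Graphs and Floquet Matrices}
Throughout, $d\ge1$ and $\Gamma$ is a connected simple graph with a free action of $\ZZ^d$ that has finitely many orbits of vertices and edges. Let $W=\{1,\dots,n\}$ be a fundamental domain and let $\calE$ be the set of edge orbits. We write $\ep=(i,j,a)$ for the orbit of the edge joining $i$ to $j+a$. The same orbit is $(j,i,-a)$ with the opposite orientation. The \demph{quotient graph} $(W,\calE)$ may have loops and multiple edges. The \demph{displacement} of a walk in it is the sum of the vectors $a$ of its oriented edges.

A \demph{labeling} $p=(v,e)$ consists of a potential $v\in\RR^W$ and weights $e\in\RR^{\calE}$. Labelings are real unless we say otherwise, and \demph{generic} means outside a proper algebraic subset. The operator
\[
(\Lc f)(u)=v_uf(u)+\sum_{u'\sim u}e_{uu'}f(u')
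\]
on $\ell^2(\Gamma)$ is unitarily equivalent to the direct integral over $\TT^d=\RR^d/2\pi\ZZ^d$ of the Hermitian matrices
\[
L(k)=\operatorname{diag}(v)+\sum_{\ep=(i,j,a)\in\calE}e_\ep\big(e^{\ii k\cdot a}E_{ij}+e^{-\ii k\cdot a}E_{ji}\big),
\]
where the $E_{ij}$ are matrix units. Another choice of $W$ conjugates $L(k)$ by a diagonal matrix with entries of the form $e^{\ii k\cdot a}$, which affects none of our statements. For $U\subseteq W$, let $L_U(k)$ be the principal submatrix indexed by $U$.

\subsection{Flat Bands, Spectral Edges and Critical Points}
The eigenvalues $\lambda_1(k)\le\dots\le\lambda_n(k)$ of $L(k)$ are the \demph{band functions}. Put $\lambda_0=-\infty$ and $\lambda_{n+1}=+\infty$. For a real or complex labeling, $\lambda$ is a \demph{flat band} if $\det(L(k)-\lambda)=0$ for all $k$.

\begin{Definition}
A \demph{spectral edge} is a boundary point $\lambda$ of the spectrum of $\Lc$. It is \demph{nondegenerate} if it is an eigenvalue of $L(k)$ for only finitely many $k$, and at each of them it is simple and the band function has definite Hessian.

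A pair $(k,\lambda)$ with $\lambda=\lambda_j(k)$ is an \demph{edge point} if either $\lambda_j$ has a local maximum at $k$ and $\lambda<\lambda_{j+1}(k)$, or $\lambda_j$ has a local minimum at $k$ and $\lambda_{j-1}(k)<\lambda$. \hfill$\diamond$
\end{Definition}

If $\lambda$ is a spectral edge and an eigenvalue of $L(k)$, then $(k,\lambda)$ is an edge point. The number of eigenvalues of $L(k)$ below a point of the adjacent gap does not depend on $k$, so a nondegenerate edge is attained by a single band function.

The \demph{Rayleigh quotient} is the function
\[
R(\psi,k)=\frac{\langle\psi,L(k)\psi\rangle}{\langle\psi,\psi\rangle}\qquad\text{on }\ \CC\PP^{n-1}\times\TT^d .
\]
A point $(\psi,k)$ is critical with value $\lambda$ exactly when $L(k)\psi=\lambda\psi$ and $\langle\psi,\partial_{k_s}L(k)\psi\rangle=0$ for $s=1,\dots,d$. Its \demph{support} is $\{j:\psi_j\ne0\}$.

\subsection{Precise formulation of the main results}
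For nonempty $U\subseteq W$ we use the following notation.
\begin{itemize}
\item $\calE(U)$ is the set of edges, loops included, with both ends in $U$, and $c(U)$ is the number of components of $(U,\calE(U))$.
\item $\partial U$ is the set of vertices outside $U$ that are adjacent to $U$, and $U'=W\smallsetminus(U\cup\partial U)$.
\item $\Lambda(U)\subseteq\ZZ^d$ is the group generated by the displacements of closed walks in $(U,\calE(U))$, and $r(U)$ is its rank.
\item For $J\subseteq\partial U$, $r(U,J)$ is the corresponding rank when the walks may also use the edges between $U$ and $J$.
\end{itemize}
Set
\[
\delta(U)=d-r(U)+c(U)-1-2|\partial U|.
\]
Since $\Gamma$ is connected, $\delta(W)=0$, and $\partial U\ne\emptyset$ whenever $U\ne W$.

\begin{Definition}\label{Def:adm}
A set $S\subseteq W$ is \demph{deficient} if $\calE(S)=\emptyset$ and $|\partial S|<|S|$. A \demph{deficient value} of $v$ is a number $\lambda$ such that $v\equiv\lambda$ on some deficient set.

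A set $U$ is \demph{admissible} if $c(U)=1$ and
\begin{equation}\label{eq:adm}
r(U,J)\ge r(U)+2|J|\qquad\text{for all }J\subseteq\partial U .
\end{equation}
An \demph{obstruction} is an admissible set with $\delta(U)>0$, that is, with $r(U)+2|\partial U|<d$. \hfill$\diamond$
\end{Definition}

A deficient set has at least two elements, because $\Gamma$ has no isolated vertex. For a maximal abelian cover, \eqref{eq:adm} says that each vertex of $\partial U$ has at least three edges to $U$, which is the admissibility condition of \cite{ABG}.

\begin{Example}
In the Lieb lattice, the two vertices of degree two form a deficient set. Next, let $\Gamma$ be $\ZZ^d$, $d\geq 2$, with the checkerboard period lattice. The quotient graph has two vertices and no loops. The set $U=\{1\}$ has $r(U)=0$ and $r(U,\{2\})=d$, so it is admissible with $\delta(U)=d-2$. Thus generic weights remove the degeneracy found in \cite{FiK} when $d=2$, but not when $d\ge3$. \hfill$\diamond$
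\end{Example}

Theorem~\ref{Thm:A} is a consequence of the next three theorems.

\begin{Theorem}\label{Thm:Flat}
Fix $v\in\CC^W$. For generic $e\in\CC^{\calE}$, the flat bands are exactly the deficient values of $v$.
\end{Theorem}

\begin{Theorem}\label{Thm:Crit}
Fix $v\in\RR^W$. For generic $e\in\RR^\calE$, the following hold for every $\lambda\in\RR$ that $v$ takes at most once.
\begin{enumerate}
\item The critical points of $R$ with value $\lambda$ form finitely many disjoint compact manifolds. On each of them the support is a fixed set $U$, and the dimension is $\delta(U)$. If $U\ne W$, then $\delta(U)\le d-2|\partial U|\le d-2$. If $\delta(U)=0$, the critical points are nondegenerate.
\item If $(k,\lambda)$ is an edge point, then $\lambda=\lambda_j(k)$ is a simple eigenvalue and its eigenvector has admissible support $U$. Near $k$ the set $\{\lambda_j=\lambda\}$ is a manifold of dimension $\delta(U)$, and the Hessian of $\lambda_j$ at $k$ has rank $d-\delta(U)$.
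\end{enumerate}
\end{Theorem}

In particular, if $d\le2$ and $v$ has distinct values, then $R$ is a Morse function for generic weights. By Lemma~\ref{Lem:Band} below, each band function is then a Morse function on the set where it is a simple eigenvalue.

\begin{Theorem}\label{Thm:Rep}
Fix $v\in\RR^W$ and a value $\lambda$ of $v$ that is not deficient. For generic $e\in\RR^\calE$, if $\lambda$ is a spectral edge, then $d\ge2$ and $\lambda$ is attained on a set of dimension at most $d-2$. If moreover $d=2$, this edge is nondegenerate.
\end{Theorem}

\section{Basic Tools and Notation}

\subsection{Semialgebraic Sets}
We regard tori as real algebraic sets through the coordinates $e^{\ii k_s}$. All exceptional sets below are defined by first order formulas, so they are semialgebraic. We use these standard facts \cite{BCR}.
\begin{itemize}
\item A semialgebraic subset of $\RR^m$ lies in a proper algebraic set if it has measure zero, or empty interior, or dimension less than $m$.
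\item Semialgebraic maps do not raise dimension. If all fibers have dimension at most $s$, they lower it by at most $s$.
\item A semialgebraic set has finitely many components, and a smooth semialgebraic function has finitely many critical values.
\item A semialgebraic map whose image in $\RR^m$ has nonempty interior has a $C^1$ section over some nonempty open set.
\end{itemize}

\subsection{Vectors with a Given Support}
Fix a nonempty $U\subseteq W$ and a vertex $o\in U$. Extending vectors by zero, we identify the points of $\CC\PP^{n-1}\times\TT^d$ with support $U$ with
\[
X_U=\{(x,k)\in(\CC\smallsetminus\{0\})^U\times\TT^d: x_o=1\}.
\]
Let $R_U$ be the restriction of $R$ to $X_U$. Define $F=F_U\colon X_U\to\CC^{\partial U}$ by
\begin{equation}\label{eq:F}
F_b(x,k)=(L(k)x)_b=\sum_{\ep=(b,j,a),\ j\in U}e_\ep\, e^{\ii k\cdot a}x_j .
\end{equation}
A point of $X_U$ is critical for $R$ if and only if it is critical for $R_U$ and is a zero of $F$.

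Write $x_j=\rho_je^{\ii\theta_j}$ with $\rho_j>0$, $\rho_o=1$ and $\theta_o=0$, and put $t=(\theta,k)$. For $\ep=(i,j,a)\in\calE(U)$ let $\ell_\ep(t)=\theta_j-\theta_i+k\cdot a$. We use the same symbol for the linear form on tangent vectors. In sums over edges, $i$ and $j$ denote the ends of $\ep$. Then
\begin{equation}\label{eq:RU}
R_U=|\rho|^{-2}\Big(\sum_{j\in U}v_j\rho_j^2+2\sum_{\ep\in\calE(U)}e_\ep\rho_i\rho_j\cos\ell_\ep(t)\Big).
\end{equation}
A critical point of $R_U$ with value $\lambda$ satisfies
\begin{gather}
\sum_{\ep\in\calE(U)}e_\ep\rho_i\rho_j\sin\ell_\ep(t)\,\ell_\ep=0\quad\text{as a linear form},\label{eq:t}\\
(v_m-\lambda)\rho_m^2+\sum_{\ep\in\calE(U),\ \ep\ni m}e_\ep\rho_i\rho_j\cos\ell_\ep(t)=0\quad\text{for }m\in U,\label{eq:rho}
\end{gather}
where loops are counted twice in \eqref{eq:rho}.

Let $K_U$ be the space of tangent vectors $\tau=(\dot\theta,\kappa)$ with $\ell_\ep(\tau)=0$ for all $\ep\in\calE(U)$. These equations can be solved for $\dot\theta$ exactly when $\kappa\perp\Lambda(U)$. The solution is then unique up to a constant on each component not containing $o$. Hence
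\begin{equation}\label{eq:dimK}
\dim K_U=d-r(U)+c(U)-1,
\end{equation}
and the forms $\ell_\ep$ span a space of dimension $|U|-c(U)+r(U)$. The subtorus $G_U$ with Lie algebra $K_U$ acts freely on $X_U$ by translating $t$. For $(\theta,\kappa)\in G_U$ we have
\begin{equation}\label{eq:gauge}
L_U(k+\kappa)=e^{\ii\theta}L_U(k)e^{-\ii\theta}.
\end{equation}
So the action preserves $\rho$, the function $R_U$, and the equation $L_U(k)x=\lambda x$.

\subsection{Three Lemmas on Eigenvalues}

\begin{Lemma}\label{Lem:First}
Let $M(s)$ be an analytic family of Hermitian matrices, with $s$ near $0\in\RR^m$. Suppose that for some $\beta>0$ no $M(s)$ has an eigenvalue in $(0,\beta)$, or none has an eigenvalue in $(-\beta,0)$. Then $\langle\psi,\partial_\sigma M(0)\psi\rangle=0$ for all $\psi\in\ker M(0)$ and $\sigma\in\RR^m$.
\end{Lemma}
\begin{proof}
By first order perturbation theory, the small eigenvalues of $M(h\sigma)$ are $h\mu+o(h)$, where $\mu$ runs over the eigenvalues of the compression of $\partial_\sigma M(0)$ to $\ker M(0)$. Since $h$ may have either sign, every $\mu$ is zero.
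\end{proof}

\begin{Lemma}\label{Lem:Band}
Let $\lambda=\lambda_j(k)$ be simple, with eigenvector $\psi$. Then $k$ is critical for $\lambda_j$ if and only if $(\psi,k)$ is critical for $R$. In that case the Hessian of $R$ is congruent to the direct sum of the Hessian of $\lambda_j$ and a nondegenerate form with $2(n-j)$ positive and $2(j-1)$ negative squares.
\end{Lemma}
\begin{proof}
Choose an analytic unit eigenvector $\psi(k)$ locally. For $\varphi\perp\psi(k)$,
\[
R(\psi(k)+\varphi,k)=\lambda_j(k)+\frac{\langle\varphi,(L(k)-\lambda_j(k))\varphi\rangle}{1+|\varphi|^2}.\qedhere
\]
\end{proof}

The next lemma is a version of the index computation in \cite{ABG}.

\begin{Lemma}\label{Lem:Hess}
Let $y=(x,k)\in X_U$ be a critical point of $R$ with value $\lambda$. Let $H$ be the Hessian of $R_U$ at $y$, let $K=\ker H$, and suppose that $dF(K)=\CC^{\partial U}$. Then the Hessian of $R$ at $y$ is congruent to the direct sum of
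\begin{enumerate}
\item the nondegenerate part of $H$,
\item a nondegenerate form of signature $(2|\partial U|,2|\partial U|)$,
\item the real quadratic form $\langle\eta',(L_{U'}(k)-\lambda)\eta'\rangle$ on $\CC^{U'}$, and
\item the zero form on a space of dimension $\dim K-2|\partial U|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write $\psi=(x,\eta,\eta')$ according to $W=U\sqcup\partial U\sqcup U'$. Let $C$ be the $\partial U\times U'$ block of $L(k)$. Since $F(y)=0$, the quadratic part of $|\psi|^2(R-\lambda)$ at $y$ is
\[
\tfrac12|x|^2H(\xi,\xi)+2\re\langle\eta,w\rangle+\langle\eta',(L_{U'}(k)-\lambda)\eta'\rangle,
\]
where $\xi$ is tangent to $X_U$ and $w=dF(\xi)+\tfrac12(L_{\partial U}(k)-\lambda)\eta+C\eta'$. Split $\xi=\xi_0+\xi_1+\xi_2$. Here $\xi_0\in K\cap\ker dF$, $\xi_1$ lies in a complement of this space in $K$, and $\xi_2$ lies in a complement of $K$. Then $H(\xi,\xi)=H(\xi_2,\xi_2)$, and $\xi_1\mapsto dF(\xi_1)$ is an isomorphism onto $\CC^{\partial U}$. Taking $w$ as a coordinate in place of $\xi_1$ gives the claim.
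\end{proof}

\subsection{Regular Energies}

\begin{Definition}\label{Def:reg}
An energy $\lambda\in\RR$ is \demph{regular} for a labeling if the following hold for every nonempty $U\subseteq W$.
\begin{itemize}
\item[(R1)] At each critical point of $R_U$ with value $\lambda$, the kernel of the Hessian of $R_U$ is $K_U$.
\item[(R2)] On each $G_U$-orbit $\calO$ of such critical points, $0$ is a regular value of $F|_{\calO}$. We put $\calN_\calO=\calO\cap F^{-1}(0)$.
\item[(R3)] For each such $\calO$, none of the ordered eigenvalues of $L_{U'}(k)$, viewed as a function on $\calN_\calO$, has a local extremum with value $\lambda$. \hfill$\diamond$
\end{itemize}
\end{Definition}

Local extrema need not be strict. Under (R1), each orbit is open in the critical set of $R_U$ at level $\lambda$. That set is semialgebraic, so there are finitely many orbits.

\section{Generic Labelings Have Only Regular Energies}\label{Sec:Generic}

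\begin{Theorem}\label{Thm:Generic}
For a generic labeling $(v,e)$, every energy is regular.
\end{Theorem}

We fix $U$ throughout this section. The function $R_U$ depends only on the labeling $p_U\in\RR^U\times\RR^{\calE(U)}$. The main difficulty comes from edges that carry no current, since varying their weights gives no first order information. For a critical point $y=(\rho,t)$ of $R_U$, put
\[
\calS(y)=\{\ep\in\calE(U):\sin\ell_\ep(t)=0\},\qquad
Q_y=\sum_{\ep\in\calS(y)}e_\ep\rho_i\rho_j\cos\ell_\ep(t)\ \ell_\ep^2 .
\]

\begin{Lemma}\label{Lem:Q}
For generic $p_U$, at every critical point $y$ of $R_U$ the kernel of the quadratic form $Q_y$ is $\bigcap_{\ep\in\calS(y)}\ker\ell_\ep$.
\end{Lemma}
\begin{proof}
Write $E=\calE(U)$ and fix $\calS\subseteq E$. For a set of edges, let $\rk$ denote the dimension of the span of their forms $\ell_\ep$. Put $u=(e^{\ii\ell_\ep(t)})_{\ep\in E}$. Let $Y$ be the set of triples $(\rho,u,p_U)$ that come from a critical point with $\calS(y)=\calS$ at which the conclusion fails. We bound $\dim Y$ by choosing the coordinates in turn.

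The vector $\rho$ has $|U|-1$ free entries. The point $u$ lies in a subtorus of dimension $\rk E$ and has $u_\ep=\pm1$ for $\ep\in\calS$. So it ranges over a set of dimension at most $\rk E-\rk\calS$.

Now fix $(\rho,u)$. Equation \eqref{eq:t} imposes $\rk(E\smallsetminus\calS)$ independent linear conditions on the weights in $E\smallsetminus\calS$. The weights in $\calS$ lie in a proper algebraic subset of $\RR^\calS$. Indeed, failure means that $Q_y$ has rank less than $\rk\calS$, and this does not happen when all its coefficients are positive. Finally, once the weights are chosen, \eqref{eq:rho} confines $v$ to a line. Therefore
\begin{align*}
\dim Y&\le(|U|-1)+(\rk E-\rk\calS)+(|E|-\rk(E\smallsetminus\calS)-1)+1\\
&\le|U|+|E|-1,
\end{align*}
because $\rk E\le\rk\calS+\rk(E\smallsetminus\calS)$. So the projection of $Y$ misses a generic $p_U$.
\end{proof}

\begin{Lemma}\label{Lem:R1}
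For generic $p_U$, condition {\rm(R1)} holds at every energy.
\end{Lemma}
\begin{proof}
The kernel of the Hessian always contains $K_U$. Suppose the lemma is false. Then, on an open set of labelings satisfying Lemma~\ref{Lem:Q}, there is a $C^1$ family $y(p)$ of critical points whose Hessian $H$ has a larger kernel. Let $\xi=(\dot\rho,\tau)\in\ker H$.

By \eqref{eq:RU}, $R_U=\sum v_jw_j+\sum e_\ep w_\ep$, where
\[
w_j=\frac{\rho_j^2}{|\rho|^2},\qquad w_\ep=\frac{2\rho_i\rho_j\cos\ell_\ep(t)}{|\rho|^2}.
\]
Differentiating the identity $dR_U(y(p))=0$ in a coordinate $p_\nu$ of $p_U$ gives
\[
H(\partial_\nu y,\cdot)+dw_\nu=0 .
\]
Hence $dw_\nu(\xi)=0$ for all $\nu$. The equations $dw_j(\xi)=0$, together with $\dot\rho_o=0$, give $\dot\rho=0$. The equations $dw_\ep(\xi)=0$ then give $\ell_\ep(\tau)=0$ for $\ep\notin\calS(y)$. Consequently, for every $\tau'$,
\[
0=H\big((0,\tau),(0,\tau')\big)=-2|\rho|^{-2}Q_y(\tau,\tau').
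\]
By Lemma~\ref{Lem:Q}, $\ell_\ep(\tau)=0$ for $\ep\in\calS(y)$ as well. So $\xi\in K_U$, a contradiction.
\end{proof}

\begin{Lemma}\label{Lem:R2}
Let $\calO$ be a $G_U$-orbit in $X_U$. For almost all weights on the edges between $U$ and $\partial U$, zero is a regular value of $F|_\calO$.
\end{Lemma}
\begin{proof}
Call a point $(x,k)\in\calO$ \demph{aligned} at $b\in\partial U$ if the numbers $e^{\ii k\cdot a}x_j$ in \eqref{eq:F} all lie on one real line through $0$. At such a point
\[
|F_b|=\Big|\sum\pm e_\ep\rho_j\Big|
\]
for some choice of signs. The vector $\rho$ is constant on $\calO$, so for generic weights none of these finitely many sums vanishes. Then no zero of $F|_\calO$ is aligned at any $b$.

Consider the open subset of $\calO$ where no alignment occurs. There the derivative of $F_b$ in the weights at $b$ maps onto $\CC$. Different vertices $b$ involve different weights, so $F$ is a submersion as a function of the point and the weights together. The parametric transversality theorem completes the proof.
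\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Generic}]
Choose $p_U$ as in Lemma~\ref{Lem:R1}. Then $R_U$ has finitely many critical orbits, and they do not depend on the other labels. By Lemma~\ref{Lem:R2}, (R2) holds for almost all weights between $U$ and $\partial U$. Fixing these weights fixes the manifolds $\calN_\calO$.

A real function on a second countable space has only countably many local extreme values. Adding a constant $s$ to $v$ on $U'$ adds $s$ to every eigenvalue of $L_{U'}(k)$ and does not change $\calN_\calO$. So (R3) holds for all but countably many $s$. By Fubini's theorem, the semialgebraic set of labelings with an energy that is not regular has measure zero.
\end{proof}

\section{Fixing the Potential}\label{Sec:Scaling}

\begin{Theorem}\label{Thm:Fix}
Fix $v\in\RR^W$. For generic $e$, every energy that $v$ takes at most once is regular for $(v,e)$.
\end{Theorem}

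Let $\Sigma$ be the set of labelings for which $0$ is not regular, and let $\one$ be the constant potential $1$. An energy $\lambda$ fails to be regular for $(v,e)$ exactly when $(v-\lambda\one,e)\in\Sigma$.

\begin{Lemma}\label{Lem:codim}
We have $\dim\Sigma\le n+|\calE|-2$.
\end{Lemma}
\begin{proof}
The pairs $(p,\lambda)$ with $\lambda$ not regular for $p$ form a set isomorphic to $\Sigma\times\RR$. Its projection to $p$ has finite fibers, because such a $\lambda$ is a critical value of some $R_U$. By Theorem~\ref{Thm:Generic}, the image has dimension at most $n+|\calE|-1$.
\end{proof}

For $\alpha\in\RR_{>0}^W$, let $\alpha\cdot p$ be the labeling with potential $\alpha_j^2v_j$ and weights $\alpha_i\alpha_je_\ep$. Its Floquet matrix is $\alpha L(k)\alpha$, where $\alpha$ is read as a diagonal matrix.

\begin{Lemma}\label{Lem:scale}
If $p\in\Sigma$, then $\alpha\cdot p\in\Sigma$.
\end{Lemma}
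\begin{proof}
The map $(x,k)\mapsto(\alpha_o\alpha^{-1}x,k)$ is a diffeomorphism of $X_U$ that commutes with $G_U$. It pulls back the new $R_U$ to the old one times a positive function. So it matches the critical points with value $0$ and the kernels of their Hessians. It pulls back the new $F$ to $\alpha_o\alpha F$. By Sylvester's law of inertia, each ordered eigenvalue of $L_{U'}(k)$ keeps its sign, and at energy $0$ condition (R3) depends only on these signs. Thus (R1)--(R3) hold at energy $0$ for $p$ if and only if they hold for $\alpha\cdot p$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Fix}]
For $m\in\RR^W$, put $\Sigma_m=\{e:(m,e)\in\Sigma\}$ and $I=\{j:m_j\ne0\}$. Let $\alpha$ range over the vectors with $\alpha_j=1$ for $j\notin I$. By Lemma~\ref{Lem:scale}, $(\alpha,e)\mapsto\alpha\cdot(m,e)$ is an injective semialgebraic map $\RR_{>0}^I\times\Sigma_m\to\Sigma$. By Lemma~\ref{Lem:codim},
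\[
\dim\Sigma_m\le|\calE|-2+(n-|I|).
\]
Take $m=v-\lambda\one$. If $\lambda$ is not a value of $v$, then $\dim\Sigma_m\le|\calE|-2$. The union over all such $\lambda$ therefore has dimension at most $|\calE|-1$. Each of the finitely many $\lambda$ that $v$ takes exactly once contributes one more set of dimension at most $|\calE|-1$.
\end{proof}

\section{The Critical Points at a Regular Energy}\label{Sec:Structure}

Together with Theorem~\ref{Thm:Fix}, the following result proves Theorem~\ref{Thm:Crit}.

\begin{Theorem}\label{Thm:Reg}
If $\lambda$ is a regular energy, then statements {\rm(1)} and {\rm(2)} of Theorem~\ref{Thm:Crit} hold for $\lambda$, and $\lambda$ is not a flat band.
\end{Theorem}

\begin{Lemma}\label{Lem:comp}
If $R_U$ has a critical point $(x,k)$ whose value $\lambda$ is regular, then $c(U)-1\le r(U)$.
\end{Lemma}
\begin{proof}
Let $x^1,\dots,x^c$ be the restrictions of $x$ to the components of $U$, with $o$ in the last one. Each satisfies $L_U(k)x^m=\lambda x^m$. Put $g_m=\langle x^m,\nabla_kL_U(k)x^m\rangle\in\RR^d$, so that $\sum g_m=0$.

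If $\kappa\perp\Lambda(U)$, then by \eqref{eq:gauge} the matrix $\partial_\kappa L_U$ is the commutator of a diagonal matrix with $L_U$. Hence $g_m\cdot\kappa=0$, and all $g_m$ lie in the span of $\Lambda(U)$.

Suppose that $\sum s_mg_m=0$ with $s_m\in\RR$ and $s_c=0$. Along the curve $x(h)=\sum(1+hs_m)x^m$, the derivatives of $R_U$ in $x$ vanish, and
\[
\nabla_kR_U=|x(h)|^{-2}\sum(1+hs_m)^2g_m=O(h^2).
\]
So the velocity of the curve lies in the kernel of the Hessian. By (R1) it has $\dot\rho=0$, which forces $s=0$. Thus $g_1,\dots,g_{c-1}$ are linearly independent.
\end{proof}

\begin{Lemma}\label{Lem:adm}
Let $c(U)=1$. If $dF(K_U)=\CC^{\partial U}$ at some zero of $F$, then $U$ is admissible.
\end{Lemma}
\begin{proof}
Choose $W$ so that the edges of a spanning tree of $U$ have $a=0$. Then $a\in\Lambda(U)$ for all edges of $\calE(U)$, and $K_U=\{(0,\kappa):\kappa\perp\Lambda(U)\}$. For $b\in\partial U$, fix an edge $(b,j_b,a_b)$ with $j_b\in U$, and let
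\begin{equation}\label{eq:Db}
D_b=\{a-a_b:(b,j,a)\in\calE,\ j\in U\}.
\end{equation}
Then $r(U,J)$ is the rank of $\Lambda(U)\cup\bigcup_{b\in J}D_b$.

If $\kappa$ is also orthogonal to $D_b$, then $dF_b(0,\kappa)=\ii(\kappa\cdot a_b)F_b=0$. So the restriction of $(dF_b)_{b\in J}$ to $K_U$ has rank at most $r(U,J)-r(U)$. By hypothesis this rank is $2|J|$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Reg}]
The critical set of $R$ at level $\lambda$ is the disjoint union of the finitely many sets $\calN_\calO$. By (R2) and \eqref{eq:dimK}, each nonempty one is a compact manifold of dimension $\delta(U)$. Lemma~\ref{Lem:comp} gives $\delta(U)\le d-2|\partial U|$. By Lemma~\ref{Lem:Hess}, the Hessian of $R$ at $(x,k)\in\calN_\calO$ has nullity
\begin{equation}\label{eq:null}
\delta(U)+2\dim_\CC\ker(L_{U'}(k)-\lambda).
\end{equation}
If $\delta(U)=0$, every point of $\calN_\calO$ is a local extremum of every function on it. So (R3) makes $L_{U'}(k)-\lambda$ invertible. This proves (1).

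Suppose that $\lambda$ is a flat band. Near a point where the rank of $L(k)-\lambda$ is maximal, the nonzero eigenvalues of $L(k)-\lambda$ stay away from $0$. By Lemma~\ref{Lem:First}, the critical set then projects onto an open subset of $\TT^d$. This is impossible, since its dimension is at most $\max(0,d-2)$.

Now let $(k,\lambda)$ be an edge point. Replacing $L$ by $-L$ if necessary, assume it is a local maximum. We use two facts.
\begin{itemize}
\item[(i)] For $k'$ near $k$, every solution $\psi\neq0$ of $L(k')\psi=\lambda\psi$ gives a critical point of $R$. This is Lemma~\ref{Lem:First}.
\item[(ii)] The vector $(|\psi_j|/|\psi|)_{j\in W}$ takes finitely many values on the critical set at level $\lambda$, since it is constant on each orbit.
\end{itemize}

\emph{The eigenvalue is simple.} By (i) and (ii), the vector in (ii) is constant on the connected set $\PP(\ker(L(k)-\lambda))$. So all eigenvectors have the same support. In an eigenspace of dimension at least two, any given coordinate vanishes on some nonzero vector. Hence $\lambda=\lambda_j(k)$ is simple. Let $y=(x,k)\in\calN_\calO\subseteq X_U$ be the corresponding critical point.

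\emph{The support is admissible.} Suppose that $c(U)\ge2$. Let $x(s)$ be obtained from $x$ by multiplying it by $s$ on one component not containing $o$. By (R2) and the implicit function theorem, for $s$ near $1$ there is $\gamma(s)\in G_U$ near the identity with $F(\gamma(s)(x(s),k))=0$. By \eqref{eq:gauge}, these points give eigenvectors of $L$ with eigenvalue $\lambda$. They are critical by (i), which contradicts (ii). So $c(U)=1$, and $U$ is admissible by Lemma~\ref{Lem:adm}.

\emph{The Hessian has rank $d-\delta(U)$.} By (i) and simplicity, projection to $\TT^d$ identifies $\calN_\calO$ near $y$ with $\{\lambda_j=\lambda\}$ near $k$. All these points are local maxima of $\lambda_j$. By Lemma~\ref{Lem:Band}, the Hessian of $R$ has exactly $2(n-j)$ positive squares at each of them. The signature of the Hessian of $R_U$ is constant on $\calO$. So, by Lemma~\ref{Lem:Hess}, the number of eigenvalues of $L_{U'}$ above $\lambda$ is constant on $\calN_\calO$ near $y$.

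If an ordered eigenvalue of $L_{U'}$ were equal to $\lambda$ at $y$, it would therefore be at most $\lambda$ nearby on $\calN_\calO$. This contradicts (R3). Hence the nullity \eqref{eq:null} is $\delta(U)$, and Lemma~\ref{Lem:Band} completes the proof of (2).
\end{proof}

\section{Flat Bands for a Fixed Potential}\label{Sec:Flat}

In this section we prove Theorem~\ref{Thm:Flat}. The absence of cancellation in the next lemma is the same phenomenon as in \cite[Section 4]{FL}.

\begin{Lemma}\label{Lem:Hall}
Fix $v\in\CC^W$, $\lambda\in\CC$ and $U\subseteq W$. Then $\det(L_U(k)-\lambda)$ vanishes for all $k$ and all $e$ if and only if there is $S\subseteq U$ such that $v\equiv\lambda$ on $S$, $\calE(S)=\emptyset$ and $|\partial S\cap U|<|S|$.
\end{Lemma}
\begin{proof}
Call an entry of $L_U(k)-\lambda$ \demph{active} if it is not identically zero in $(k,e)$. The pattern of active entries is symmetric. If $S$ exists, the columns in $S$ have active entries in fewer than $|S|$ rows, so the determinant vanishes.

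Suppose that no such $S$ exists. For a set $T$ of columns, let $T^*$ be the set of rows with an active entry in these columns. Assume that $|T^*|<|T|$, and put $S=T\smallsetminus T^*$. No entry in $S\times S$ is active, so $v\equiv\lambda$ on $S$ and $\calE(S)=\emptyset$. By symmetry, $S^*\subseteq T^*\smallsetminus T$. Thus $|\partial S\cap U|=|S^*|<|S|$, a contradiction. So $|T^*|\ge|T|$ for all $T$, and Hall's theorem gives a permutation $\sigma$ of $U$ with all entries $(j,\sigma(j))$ active.

Keep one edge for each unordered pair $\{j,\sigma(j)\}$ with $\sigma(j)\ne j$, and one loop at each fixed point where $v_j=\lambda$. Set all other weights to zero. The matrix becomes block diagonal, with one block for each cycle of $\sigma$. A block of size one is a nonzero constant or $2e_\ep\cos(k\cdot a)$. A block of size two has determinant equal to a constant minus $e_\ep^2$. For a longer cycle with displacement $a$, the product of its weights occurs in the determinant with coefficient $\pm2\cos(k\cdot a)$. None of these determinants vanishes identically.
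\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Flat}]
Lemma~\ref{Lem:Hall} with $U=W$ shows that deficient values are always flat bands, and that the other values of $v$ are not flat bands for generic $e$. It remains to exclude the energies that are not values of $v$.

Let $Z$ be the algebraic set of complex labelings for which $0$ is a flat band. The labelings with some flat band form the constructible set $Z+\CC\one$. Flat bands of real labelings are real. By Theorems~\ref{Thm:Generic} and~\ref{Thm:Reg}, this set therefore contains no generic real labeling, and so it is not Zariski dense. This recovers the theorem of \cite{FL} for connected graphs. A labeling has at most $n$ flat bands, so $\dim_\CC Z\le n+|\calE|-2$.

The set $Z$ is invariant under $p\mapsto\alpha\cdot p$ for $\alpha\in(\CC\smallsetminus\{0\})^W$. If $m\in\CC^W$ has no zero entry, the map $(\alpha,e)\mapsto\alpha\cdot(m,e)$ has finite fibers. Hence $\{e:(m,e)\in Z\}$ has dimension at most $|\calE|-2$. Taking the union over $m=v-\lambda\one$, with $\lambda$ not a value of $v$, gives a constructible set of dimension at most $|\calE|-1$.
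\end{proof}

\section{Repeated Values of the Potential}\label{Sec:Repeated}

In this section we prove Theorem~\ref{Thm:Rep}. Fix $v$ and $\lambda$ as in that theorem and put $M(k)=L(k)-\lambda$. The set of weights for which $\lambda$ is a spectral edge is the union over $j$ of the semialgebraic sets
\[
\{e:\max\lambda_j=\lambda<\min\lambda_{j+1}\}\quad\text{and}\quad\{e:\max\lambda_{j-1}<\lambda=\min\lambda_j\}.
\]
Let $\Omega$ be the union of their interiors. It suffices to consider generic $e\in\Omega$. For $e\in\Omega$, Lemma~\ref{Lem:First} applies in the variables $(k,e)$, and gives
\begin{equation}\label{eq:stat}
\langle\psi,\partial_{k_s}M\,\psi\rangle=\langle\psi,\partial_{e_\ep}M\,\psi\rangle=0\qquad\text{for all }\psi\in\ker M(k),\ s\text{ and }\ep.
\end{equation}

\begin{Lemma}\label{Lem:indep}
For generic $e\in\Omega$, the support $U$ of any nonzero $\psi\in\ker M(k)$ satisfies $v\equiv\lambda$ on $U$ and $\calE(U)=\emptyset$.
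\end{Lemma}
\begin{proof}
By \eqref{eq:stat}, $\cos\ell_\ep(t)=0$ for all $\ep\in\calE(U)$. Then \eqref{eq:rho} gives $v\equiv\lambda$ on $U$.

Let $C$ be a component of $U$. Multiply $\psi$ by $s$ on $C$, and divide the weights between $C$ and $\partial U$ by $s$. The new vector is in the kernel for the new weights, and these lie in $\Omega$ when $s$ is near $1$. The contribution of $C$ to $\langle\psi,\nabla_kM\psi\rangle$ is multiplied by $s^2$, and the other contributions do not change. By \eqref{eq:stat}, the contribution of $C$ is zero. So $\psi|_C$ gives a critical point of $R_C$, and \eqref{eq:t} reads
\[
\sum_{\ep\in\calE(C)}\pm\, e_\ep\rho_i\rho_j\,\ell_\ep=0 .
\]
For fixed signs and fixed $\rho$, these are $|C|-1+r(C)$ independent linear conditions on $e$. Up to a common factor, the products $\rho_i\rho_j$ depend on at most $|C|-1$ parameters. So $r(C)=0$ for generic $e$.

When $r(C)=0$, the numbers $\ell_\ep(t)$ sum to $0$ modulo $2\pi$ along every closed walk in $C$. Each of them is an odd multiple of $\pi/2$, so $C$ is bipartite. Suppose that $C$ has an edge. Rescaling $\rho$ on either side changes the products only by a common factor, so they depend on at most $|C|-2$ parameters. Once more there are more conditions than parameters, and $e$ is not generic.
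\end{proof}

For a set $U$ with $\calE(U)=\emptyset$, let $B=B(k)$ be the $\partial U\times U$ block of $L(k)$, so that $F=Bx$. At a zero of $F$, the derivative of $F$ in $x$ has the same range as $B$, because $Bx=0$ and $x_o=1$. For $\eta\in\CC^{\partial U}$ and an edge $\ep=(b,j,a)$ from $\partial U$ to $U$, put $\zeta_\ep=\overline{\eta_b}\,e^{\ii k\cdot a}x_j$.

\begin{Lemma}\label{Lem:regF}
Let $\calE(U)=\emptyset$. For generic $e$, zero is a regular value of $F\colon X_U\to\CC^{\partial U}$.
\end{Lemma}
\begin{proof}
Otherwise, on an open set of weights there is a $C^1$ choice of $(x,k)$ and $\eta\ne0$ with $F=0$ and $\re\langle\eta,dF\rangle=0$. The range of $B$ is a complex subspace, so $\eta^*B=0$. Differentiating $F=0$ in $e_\ep$ and pairing with $\eta$ gives $\re\zeta_\ep=0$.

After shrinking the open set, the support $J$ of $\eta$ is constant, and $\zeta_\ep=\ii s_\ep|\eta_b|\rho_j$ with constant signs $s_\ep$ on the edges between $J$ and $U$. Let $\widehat B$ be the real $J\times U$ matrix whose $(b,j)$ entry is the sum of $s_\ep e_\ep$ over the edges from $b$ to $j$. The equations $Bx=0$ and $\eta^*B=0$ give
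\[
\widehat B\rho=0\qquad\text{and}\qquad(|\eta_b|)_{b\in J}^{T}\,\widehat B=0 .
\]
Choose an edge $\ep=(b,j,a)$ between $J$ and $U$. Differentiate the first identity in $e_\ep$ and multiply on the left by $(|\eta_b|)_{b\in J}^T$. This gives $s_\ep|\eta_b|\rho_j=0$, which is false.
\end{proof}

\begin{Lemma}\label{Lem:rest}
Let $d=2$. Suppose that $\calE(U)=\emptyset$, $v\equiv\lambda$ on $U$ and $|\partial U|=|U|$. For generic $e$, the matrix $L_{U'}(k)-\lambda$ is invertible at every zero $(x,k)$ of $F$ at which $dF$ is onto and $\dim\ker B(k)=1$.
\end{Lemma}
\begin{proof}
Suppose that $\det(L_{U'}(k)-\lambda)$ vanishes identically in $(k,e)$. Let $S\subseteq U'$ be the set given by Lemma~\ref{Lem:Hall}. Then $U\cup S$ spans no edge, and its boundary lies in $\partial U\cup(\partial S\cap U')$. So $U\cup S$ is deficient, contrary to the assumption on $\lambda$. Hence, for generic weights on $\calE(U')$, the determinant vanishes only on a null set $T\subset\TT^2$. Fix such weights.

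At a zero as in the statement, $dF$ is invertible, since $\dim X_U=2|\partial U|$. So the zero is locally a smooth function of the weights between $U$ and $\partial U$. We claim that the resulting map $e\mapsto k$ is a submersion. Write the range of $B$ as $\eta^\perp$. Variations $\kappa$ of $k$ and $\dot e$ of $e$ can be completed by a variation of $x$ to a tangent vector of $\{F=0\}$ exactly when
\[
\ii\sum_\ep e_\ep(\kappa\cdot a)\zeta_\ep+\sum_\ep\dot e_\ep\zeta_\ep=0 .
\]
Since $dF$ is onto, the first term takes all complex values as $\kappa$ varies. So the $\zeta_\ep$ span $\CC$ over $\RR$, and the equation can be solved for $\dot e$ for every $\kappa$. This proves the claim.

Countably many such local maps account for all the zeros in question, and the preimage of $T$ under each is null. Fubini's theorem finishes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Rep}]
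Let $e\in\Omega$ be generic. By Lemma~\ref{Lem:indep}, the pairs $(\psi,k)\in\CC\PP^{n-1}\times\TT^d$ with $M(k)\psi=0$ form the union of the sets $F_U^{-1}(0)$, over the $U$ with $\calE(U)=\emptyset$ and $v\equiv\lambda$ on $U$. Since $\lambda$ is not deficient, $|\partial U|\ge|U|$ for each such $U$. By Lemma~\ref{Lem:regF}, each nonempty set $F_U^{-1}(0)$ is a manifold of dimension
\[
2(|U|-1)+d-2|\partial U|\le d-2 .
\]
This proves the first assertion.

Let $d=2$. Then there are finitely many pairs $(\psi,k)$, so $\ker M(k)$ is one-dimensional at each of them. Each support has $|\partial U|=|U|$. Also $\dim\ker B(k)=1$, because $\ker B(k)$ extends by zero to a subspace of $\ker M(k)$. Since $R_U\equiv\lambda$, Lemma~\ref{Lem:Hess} applies with $H=0$ and $K$ the whole tangent space. By Lemma~\ref{Lem:rest}, the Hessian of $R$ is nondegenerate. By Lemma~\ref{Lem:Band}, so is the Hessian of the band function, and at an extremum it is then definite.
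\end{proof}

\section{Proofs of Theorems~\ref{Thm:A} and~\ref{Thm:B}}\label{Sec:Final}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:A}]
A proper algebraic subset of $\CC^\calE$ meets $\RR^\calE$ in a proper algebraic subset, so (1) follows from Theorem~\ref{Thm:Flat}. For a spectral edge that $v$ takes at most once, (2) and (3) follow from Theorem~\ref{Thm:Crit}. For the finitely many values of $v$ that are repeated but not deficient, they follow from Theorem~\ref{Thm:Rep}.
\end{proof}

For Theorem~\ref{Thm:B} we need Rado's theorem \cite{Rado}: a finite family $(A_s)_{s\in I}$ of finite subsets of a vector space has a linearly independent system of representatives if and only if $\bigcup_{s\in J}A_s$ has rank at least $|J|$ for every $J\subseteq I$.

\begin{proof}[\bf Proof of Theorem~\ref{Thm:B}]
(1) Without obstructions, Theorem~\ref{Thm:Crit}(2) gives $\delta(U)=0$ at every edge point. So the points where a spectral edge is attained are isolated, hence finite in number, and the Hessian at each has full rank. The statement for generic pairs $(v,e)$ follows by Fubini's theorem.

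\smallskip
(2) Let $U$ be an obstruction, so $U\ne W$. Choose $W$ and the sets $D_b$ as in \eqref{eq:Db}. Let $T_0\subseteq\TT^d$ be the subtorus with Lie algebra $\Lambda(U)^\perp$. It has dimension $d-r(U)$, and $L_U(k)=L_U(0)$ for $k\in T_0$.

Suppose that the weights on $\calE(U)$ are positive. By the Perron--Frobenius theorem, the largest eigenvalue $\lambda_*$ of $L_U(0)$ is simple, with a positive eigenvector $x$. The triangle inequality gives $L_U(k)\le\lambda_*$ for all $k$. Suppose also that $L_{W\smallsetminus U}(k)>\lambda_*$ for all $k$, which holds when $v$ is large enough outside $U$. By the min-max principle,
\[
\lambda_{|U|}(k)\le\lambda_*<\lambda_{|U|+1}(k)\qquad\text{for all }k.
\]
If $k\in T_0$ and $F(x,k)=0$, then $\lambda_*$ is an eigenvalue of $L(k)$. So $\lambda_*$ is then a spectral edge, attained at $k$.

Apply Rado's theorem in $\RR^d/\operatorname{span}\Lambda(U)$ to the family that contains each $D_b$ twice. Its hypothesis is \eqref{eq:adm}. We obtain vectors $f_b,f_b'\in D_b$, for $b\in\partial U$, that are jointly independent modulo $\Lambda(U)$. Hence
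\[
T_0\to\TT^{2|\partial U|},\qquad k\mapsto(k\cdot f_b,\ k\cdot f_b')_{b\in\partial U}
\]
is a surjective submersion. For each $b$, choose three edges $(b,j,a)$ to $U$ with $a=a_b$, $a_b+f_b$ and $a_b+f_b'$. Give each of them the weight $1/x_j$, and give all other edges between $U$ and $\partial U$ the weight $0$. Then
\[
F_b(x,k)=e^{\ii k\cdot a_b}\big(1+e^{\ii k\cdot f_b}+e^{\ii k\cdot f_b'}\big).
\]
So $F(x,\cdot)|_{T_0}$ has a zero with surjective derivative, at any point where $k\cdot f_b=2\pi/3$ and $k\cdot f_b'=-2\pi/3$ for all $b$.

Take all remaining weights nonnegative and $v$ large outside $U$. The zero just found, and the strict inequalities above, persist for all nearby labelings, and $x$ varies continuously. For these labelings the edge $\lambda_*$ is attained on a manifold of dimension $d-r(U)-2|\partial U|=\delta(U)>0$. They include an open set with positive weights.

\smallskip
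(3) Let $U\ne W$ be admissible. Then $U$ is a component of the quotient graph with $\partial U$ deleted, and
\begin{equation}\label{eq:bound}
2\le r(U)+2|\partial U|\le r(U,\partial U)\le d .
\end{equation}
For $d\le2$ this forces $\delta(U)=0$, which proves (a). In cases (b) and (c) we show that no such $U$ exists.

(b) Let $d'$ be the number of indices $s$ with $q_s\ge2$. Every vertex has loops in the other directions, so $r(U)\ge d-d'$. By \eqref{eq:bound}, $1\le|\partial U|\le d'/2<d'$. The quotient graph contains a spanning Cartesian product of $d'$ paths with at least two vertices each, and such a product is $d'$-connected \cite{Sab}. Therefore $U=W\smallsetminus\partial U$. In each direction with $q_s\ge2$ there are at least $2^{d'-1}\ge d'$ disjoint closed coordinate lines, and one of them avoids $\partial U$. Thus $r(U)=d$, contradicting \eqref{eq:bound}.

(c) By (a) we may assume $d\ge3$. Let $W_0$ be a fundamental domain for $\ZZ^d$. Let $\Pi$ be a finite connected subgraph of $\Gamma$ that contains $W_0$ and its translates by the $d$ standard basis vectors. For $a\in(\ZZ/N)^d$, let $\Pi_a$ be the image of $\Pi+a$ in $\Gamma/N\ZZ^d$. Call $a$ \demph{bad} if $\Pi_a$ meets $\partial U$. By \eqref{eq:bound}, at most $m=d\,|\Pi|$ points are bad, where $|\Pi|$ is the number of vertices of $\Pi$.

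Let $N>m$. Let $A$ be the union of all hyperplanes $\{a_s=\text{const}\}$ in $(\ZZ/N)^d$ that contain no bad point. Then $A$ is connected, contains a full line in every direction, and omits at most $m^d$ points. So $\bigcup_{a\in A}\Pi_a$ is connected, avoids $\partial U$, and contains closed walks whose displacements have rank $d$. Since $r(U)<d$, the component $U$ is disjoint from this union. Hence $|U|\le m^d|W_0|$.

It follows that cycles in $U\cup\partial U$ have length bounded independently of $N$. Their displacements in $\ZZ^d$ are therefore bounded. They also lie in $N\ZZ^d$, so they vanish when $N$ is large. Then $r(U,\partial U)=0$, contradicting \eqref{eq:bound}.
\end{proof}

\begin{Remark}
The results do not extend from edge points to all local extrema of band functions, even for $d=2$. Take a star with center $0$ and leaves $1,2,3$. Attach loops with displacements $(1,0)$, $(0,1)$, $(1,1)$ to the leaves, and let $h_j(k)$ be the corresponding diagonal entries of $L(k)$.

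For $v=0$ and unit weights, $h_1=h_2=h_3=-1$ at $k=(2\pi/3,2\pi/3)$, and $\lambda_2=\lambda_3=-1$ there. The gradients of the $h_j$ sum to zero and span $\RR^2$. So the compression of $\partial_\kappa L$ to the eigenspace $\{\psi_0=0,\ \psi_1+\psi_2+\psi_3=0\}$ has determinant $-\frac16\sum_j(\partial_\kappa h_j)^2$, which is negative for $\kappa\ne0$. Thus $\lambda_2$ has a conical maximum and $\lambda_3$ has a conical minimum. The transverse solution of $h_1=h_2=h_3$ and the sign of this determinant both persist for all nearby labelings. \hfill$\diamond$
\end{Remark}

\end{document}
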